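\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\usepackage[letterpaper,margin=1in]{geometry}
\parskip\smallskipamount
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cv}{\mathcal{V}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The creep law for a driven interface in a random medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the heat bath dynamics of a one dimensional interface that is pushed by a force $f$ through a quenched i.i.d.\ potential. For the potential of the inverse-gamma polymer, with any sufficiently large fixed shape parameter, we show that the long time velocity lies between $\exp(-Cf^{-1/4})$ and $\exp(-cf^{-1/4})$ for all small $f$. This is the creep law predicted by Ioffe and Vinokur and by Nattermann in 1987. The barriers that the interface must cross are valleys of free energy profiles. We control them by the scheme that Basu and Bhattacharjee \cite{BB24} used for extrema of Airy processes: one point estimates are upgraded to bounds on extrema over boxes, and matching extrema are produced by independent trials in disjoint regions. A multiscale Poincar\'e inequality and a Peierls argument along convex curves turn these static estimates into bounds on the dynamics.
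\end{abstract}
\maketitle

\section{Introduction and statement of main results}

An elastic line in a quenched random potential is a standard model for domain walls in disordered magnets and for flux lines in superconductors. Under a small force $f$ the line advances by thermal activation. The \emph{creep law} \cite{IV87,Na87} asserts that its velocity behaves like $\exp(-cf^{-1/4})$. The exponent comes from KPZ scaling. A piece of length $n$ that moves by $n^{2/3}$ gains energy $fn^{5/3}$ and is expected to meet a barrier of order $n^{1/3}$ \cite{HH85}, and the two balance at $n=f^{-3/4}$. The law is supported by renormalisation group calculations \cite{CGL00} and by experiment \cite{Le98}; see \cite{FF21} for a review. To our knowledge it has not been proved for any microscopic model. In this paper we prove it for the inverse-gamma polymer.

Let $\LL=\{(x,y)\in\Z^2:x+y\text{ even}\}$. For $z\in\LL$ let $V(z)=\log(\theta/G_z)$, where the $G_z$ are i.i.d.\ Gamma$(\theta)$ variables. An \emph{interface} is a function $\eta:\Z\to\Z$ with steps $\pm1$ and graph in $\LL$. Its formal weight is
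\[
\mu(\eta)=\exp\sum_x\bigl(V(x,\eta(x))+f\eta(x)\bigr).
\]
Each height $\eta(x)$ is resampled at rate one from its conditional law under $\mu$ given $\eta(x\pm1)$. Let $\eta_t$ be this process, started from the flat interface with values in $\{0,1\}$. Our first result is the creep law.

\begin{theorem}\label{t:main}
There is $\theta_0$ such that for each $\theta\ge\theta_0$ there are $c_\theta,C_\theta,f_0>0$ with the following property. For every $f\in(0,f_0)$, almost surely,
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item $\displaystyle\limsup_{t\to\infty}\eta_t(0)/t\le\exp(-c_\theta f^{-1/4})$,
\item $\displaystyle\liminf_{t\to\infty}\eta_t(0)/t\ge\exp(-C_\theta f^{-1/4})$.
\end{enumerate}
\end{theorem}

The closest rigorous results that we know concern zero temperature dynamics among random obstacles. There the interface is pinned at small force \cite{DDS11} and moves at large force \cite{CDL10,DS12}, and \cite{BT15} gives a finite size criterion for positive speed. Thermal activation plays no role in those models.

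Our second result shows that the same time scale governs the start of the motion.

\begin{theorem}\label{t:hit}
Let $\theta\ge\theta_0$ and $\tau_R=\inf\{t:\eta_t(0)\ge R\}$. As $f\to0$, uniformly in $f^{-1}\le R\le\exp(f^{-1/4})$,
\[
\P\bigl(c_\theta f^{-1/4}\le\log\tau_R\le C_\theta f^{-1/4}\bigr)\to1.
\]
\end{theorem}

\begin{remark}
The parameter $\theta$ stays fixed as $f\to0$. We expect that some lower bound on $\theta$ is necessary in Theorem \ref{t:main}, (ii), since a single site holds the interface for a time of order $e^{V}$, which has tail exponent $\theta$. We do not determine the best $\theta_0$. Nor do we prove that $\eta_t(0)/t$ converges, or identify a sharp constant in the exponent.
\end{remark}

\subsection{The interface and the inverse-gamma polymer}
Attach a rate one Poisson clock with uniform marks to each \emph{face}, that is, to each $(x,y)$ with $x+y$ odd. When it rings and $\eta(x\pm1)=y$, set $\eta(x)=y+1$ if the mark is below the conditional probability of that value, and $\eta(x)=y-1$ otherwise. Floors, ceilings and pinned endpoints are imposed by suppressing moves. This coupling preserves the order of two interfaces whose constraints are ordered. Hence finite volume Gibbs measures increase stochastically with the endpoints, the floor and the ceiling.

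In the absence of suppressed moves, order can be lost in a column only after it is lost in a neighbouring one. If one of the two interfaces lives in a slab of height $H\ge2$, this also requires a ring at one of at most $H$ faces of the column. A Poisson tail bound therefore gives
\begin{equation}\label{e:cone}
\P(\text{a loss of order travels $10HT$ columns in a given direction in time $T$})\le e^{-HT}.
\end{equation}

For $p=(a,y)$ and $q=(b,y')$ that can be joined by a path, with $d=b-a>0$, let $Z(p,q)$ be the sum of $\exp\sum_{a<x\le b}V(x,\eta(x))$ over such paths. We call $d$ the length of the pair. Note that $Z$ contains no force. With $\Psi$ the digamma function, the limiting free energy at slope $\sigma$ is \cite{Se12}
\[
\Lambda(\sigma)=\log\theta+\inf_{0<\rho<\theta}\Bigl(-\tfrac{1+\sigma}2\Psi(\rho)-\tfrac{1-\sigma}2\Psi(\theta-\rho)\Bigr).
\]
We write $X(p,q)=\log Z(p,q)-d\Lambda((y'-y)/d)$.

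Given a corner $o\in\LL$, use Gamma$(\rho)$ variables on the ray $o+(j,j)$ and Gamma$(\theta-\rho')$ variables on the ray $o+(j,-j)$, $j\ge1$. Let $Z^{\rho,\rho'}(z)$ be $Z(o,z)$ in this environment, and let $Z^\rho=Z^{\rho,\rho}$. We use three known facts.

\begin{enumerate}[label=(S\arabic*)]
\item \cite{Se12} The ratios of $Z^\rho$ across steps $(1,1)$ and $(1,-1)$ have the laws of $\theta/\mathrm{Gamma}(\rho)$ and $\theta/\mathrm{Gamma}(\theta-\rho)$. They are independent along any nearest neighbour path of $\LL$ in the cone whose height is monotone.
\item \cite{Se12} If $R\ge1$, $|\rho-\theta/2|\le Rn^{-1/3}$, $|y|\le Rn^{2/3}$ and $n$ is large, then $\Var\log Z^\rho(o+(n,y))\le C_\theta Rn^{2/3}$. This is the variance bound in the characteristic direction, combined with (S1).
\item \cite{Se12,BCD21} The variables $X(p,q)/d^{1/3}$, over all pairs with slope in $[-\frac12,\frac12]$, form a tight family.
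\end{enumerate}

\subsection{One point estimates}
The following statements are standard or follow quickly from known arguments. Proofs are included in Section \ref{s:poly} because the dependence on $\theta$ matters. Throughout, $\theta$ is large and $c,C$ are absolute constants.

\begin{proposition}\label{p:shape}
We have $\Lambda''\le-1$ on $(-1,1)$, $\Lambda''\ge-1.1$ on $[-\frac14,\frac14]$, $\Lambda''\ge-2$ on $[-\frac12,\frac12]$, and $|\Lambda|\le1$.
\end{proposition}

\begin{proposition}\label{p:tails}
For a pair of length $d$ with slope in $[-\frac12,\frac12]$,
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item $\P(X\ge v+C)\le\exp(-c\theta v^{3/2}d^{-1/2})$ for $0\le v\le d$,
\item $\P(X\le-v)\le C_\theta\exp(-c_\theta v^2d^{-2/3})$ for $v\ge0$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{p:crude}
Let $M(p,d)$ be the maximum of $\sum|V|$ over paths of length $d$ from $p$. Given $\delta,K>0$, for $\theta$ sufficiently large we have $\P(M(p,d)\ge\delta v)\le e^{-Kv}$ for all $v\ge d$. Moreover $|X(p,q)|\le M(p,d)+\delta d+\log(d+1)$ for every pair of length $d$.
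\end{proposition}

\subsection{Our contributions and an outline of the proofs}
An interface that advances must visit every height on its way. The time it needs is therefore set by the \emph{minima} of the profiles $y\mapsto\log Z(p,(x,y))Z((x,y),q)$. Basu and Bhattacharjee \cite{BB24} located the extrema of such profiles in last passage percolation by two arguments. They ruled out large extrema by comparing a whole interval with one nearby point through superadditivity, and they produced extrema by independent trials in disjoint parallelograms. We use both arguments, though not the sharp constants of \cite{BB24}.

For Theorem \ref{t:main}, (i), independent trials produce a valley of depth of order $f^{-1/4}$ in most cells of a grid. We chain these valleys by Lipschitz percolation, as was done for obstacles in \cite{DDS11}.

Part (ii) is harder. Valleys of every depth occur, and waiting for the interface to cross each one unaided takes too long. We show that a sharp bend lets it advance by moves on a smaller scale. At barrier height $U$, a bad box of length $k$ can only hold a bend of angle about $s=\sqrt{U/k}$, and it has probability at most $e^{-KUs}$. A stuck interface must bend by a total angle of order one, which costs $e^{-cKU}$. The contact point argument behind this is borrowed from the Alexandrov--Bakelman--Pucci estimate. Inside a good box we prove a Poincar\'e inequality, a positive temperature form of the hierarchical construction proposed in \cite{MDK95}. A renormalisation in the spirit of \cite{BT15} then gives linear growth.

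\subsection{Notations}\label{s:not}
Constants $c_\theta,C_\theta$ may depend on $\theta$, and $f$ is always small depending on $\theta$. The law $\P$ covers both the potential and the clocks. We omit integer parts when they do not matter.

A \emph{box} $B$ at level $U$ has a centre $(x_B,y_B)$, a slope $|\sigma|\le1/5$ and a scale $k\ge U$. Set
\[
s=\sqrt{U/k},\qquad u(d)=U(d/k)^{1/4},\qquad w(d)=\sqrt{d\,u(d)}=sk(d/k)^{5/8},\qquad d_0=Us^{2/3}.
\]
Thus $u(d_0)=w(d_0)=d_0$. The \emph{range} of $B$ is $[x_B-3k,x_B+3k]$. Its \emph{axis} is the line of slope $\sigma$ through the centre. The box consists of the points over the range within vertical distance $100sk$ of the axis. For a pair of length $d$, let $h$ be its height difference minus $\sigma d$. We call $B$ \emph{good} if, for every pair over the range with at least one point in $B$,
\begin{equation}\label{e:good}
|X(p,q)|\le\vep\bigl(u(d)+d_0+h^2/d\bigr),
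\end{equation}
and if $\sum|V|\le d_0$ along every path over the range that starts in $B$ and has length at most $3d_0$. Here $\vep$ is a small absolute constant, fixed in Section \ref{s:bar}. Boxes with disjoint ranges are independent.

\begin{proposition}\label{p:box}
Given $K$, for $\theta$ sufficiently large there is $A_0=A_0(\theta,K)$ such that every box with $U\ge A_0k^{1/3}$ is bad with probability at most $e^{-KUs}$.
\end{proposition}

All our boxes satisfy $U\ge A_0k^{1/3}$. Hence $k\le U^3$, $d_0\ge U^{1/3}$ and $Us\ge A_0^{3/2}$.

We record one consequence of goodness. Let $p,q\in B$ have $d\ge d_0/30$ and $|h|\le5w(d)$. Let $z$ split the length as $d_1+d_2$ and lie at vertical distance $y$ from the chord. By Proposition \ref{p:shape}, passing through $z$ lowers the deterministic term by at least $\frac12y^2(d_1^{-1}+d_2^{-1})$. So \eqref{e:good} gives
\begin{equation}\label{e:dev}
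Z(p,z)Z(z,q)/Z(p,q)\le\exp\bigl(-y^2/d+C\vep u(d)\bigr).
\end{equation}

\subsection{Organisation of the paper}
Sections \ref{s:up} and \ref{s:low} prove the two halves of Theorems \ref{t:main} and \ref{t:hit}. The deterministic barrier estimates used in Section \ref{s:low} are proved in Section \ref{s:bar}. All polymer estimates are proved in Section \ref{s:poly}.

\section{Upper bound on the velocity: Proof of Theorem \ref{t:main}, (i)}\label{s:up}

The upper bound follows from the next result, which says that one slab holds the interface for a long time. Let $H=2\lfloor1/(6f)\rfloor$.

\begin{theorem}\label{t:slab}
There is $c_\theta>0$ such that the following holds with $T=\lceil\exp(c_\theta f^{-1/4})\rceil$ and $W=20HT$. There is an event of probability $1-o(1)$ on which every trajectory with $\eta_0\le0$ on $[-W,2W]$ satisfies $\eta_t\le H$ on $[0,W]$ for all $t\le T$. The event depends only on the potential and clocks at heights in $[0,H)$ and on independent auxiliary randomness.
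\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:main}, (i), and of the lower bound in Theorem \ref{t:hit}]
Call $(j,i,m)$ a \emph{leak} if the event above fails after translation by $jH$ in height, $iW$ in space and $mT$ in time. Leaks with distinct $j$ are independent. Call $(j,i,m)$ \emph{reached} if $\eta_t(x)>(j+1)H$ for some $x\in[iW,(i+1)W]$ and $t\in[mT,(m+1)T]$.

Let $j\ge1$ and let $(j,i,m)$ be reached. Then $(j-1,i,m)$ is reached. If $(j,i,m)$ is not a leak, then $m\ge1$ and $(j-1,i',m-1)$ is reached for some $|i'-i|\le1$. So if $(N,0,m)$ is reached with $m\le N/2$, there is a chain through $j=N,\dots,1$ that contains at least $N/2$ leaks. There are at most $N4^N$ chains. For small $f$ the probabilities are summable in $N$, and Borel--Cantelli gives $\limsup\eta_t(0)/t\le2H/T$.

Finally, if $(1,0,0)$ is not a leak then $\eta_t(0)\le2H<1/f$ up to time $T$.
\end{proof}

For Theorem \ref{t:slab} we need valleys. The next lemma is proved in Section \ref{s:poly}. Let $n$ and $w\approx\sqrt A\,n^{2/3}$ be even, let $p^\pm=(\pm n,2w)$, and let $S(y)=\log Z(p^-,(0,y))+\log Z((0,y),p^+)$.

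\begin{lemma}\label{l:valley}
Given $A\ge1$ and $\kappa>0$ there is $\delta>0$ such that, for $n$ large, with probability at least $1-\kappa$ there are even $0\le y'<y\le w$ with $S(y)\le S(y')-2\delta n^{1/3}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:slab}]
Take $n\approx af^{-3/4}$. Let $\pi$ be the Gibbs measure, with force, on paths from $p^-$ to $p^+$ that stay in $|\eta|\le50w$. Call an even $y\in[0,w]$ a \emph{gate} if
\[
\pi\bigl(\eta(0)=y\text{ or }\max\eta\ge20w\bigm|\eta(0)\le y\bigr)\le e^{-\delta n^{1/3}}.
\]
We claim that a gate exists with probability at least $1-2\kappa$, for suitable $A,\delta,a$.

Choose $A$ so large that the box with centre $0$, slope $0$, scale $n$ and level $U=An^{1/3}$ is good with probability at least $1-\kappa$. Take $\delta\le1$, $y$ and $y'$ from Lemma \ref{l:valley}. By \eqref{e:dev}, the unforced polymer through $(0,y)$ or $(0,y')$ reaches $|\eta|\ge20w$ with probability at most $Cn^2e^{-2U}$. On the support of $\pi$ the force changes weights by at most $e^{Cfnw}$, and $fnw\approx a^{4/3}\sqrt A\,n^{1/3}$. By monotonicity, the conditional probability above is at most
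\[
Ce^{Cfnw}\bigl(e^{S(y)-S(y')}+n^2e^{-2U}\bigr).
\]
For small $a$ this proves the claim.

Call $(i,j)$ open if a gate exists after translation by $(in,jw)$. This percolation has an absolute range of dependence. For small $\kappa$ it dominates a Bernoulli percolation with parameter close to one \cite{LSS97}. By \cite{DDGHS10} there is then a $1$-Lipschitz $F:\Z\to\{51,52,\dots\}$ such that every $(i,F(i))$ is open and the $F(i)$ have a uniform exponential tail.

Let $T=\lceil e^{\delta n^{1/3}/10}\rceil$. Since $H/w\gg\log W$, with probability $1-o(1)$ such an $F$ exists over $[-W,2W]$ with $(F+51)w<H$. Choose one using only the slab, and let $y_i$ be the heights of its gates.

Consider the dynamics on the smallest interval with ends in $n\Z$ that contains $[-W/2,3W/2]$. Pin its ends at their gates. Impose the floor $0$, the constraints $\eta(in)\le y_i$, and the ceiling $(F(i)+25)w$ on $[in,(i+1)n)$. Start it in equilibrium.

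We have $y_{i\pm1}\le(F(i)+2)w$. Hence its law on $[(i-1)n,(i+1)n]$ is dominated by the translate of $\pi(\cdot\mid\eta(0)\le y)$. The expected number of upward moves suppressed by gates or ceilings before time $T$ is therefore at most $CWTe^{-\delta n^{1/3}}=o(1)$. If none is suppressed, this process stays above every trajectory in the statement, except for a loss of order that enters through the ends. That is excluded on $[0,W]$ by \eqref{e:cone}.
\end{proof}

\section{Lower bound on the velocity: Proof of Theorem \ref{t:main}, (ii)}\label{s:low}

The main step is the following estimate. It is essential that $C_1$ does not depend on $K$.

\begin{theorem}\label{t:step}
There is an absolute constant $C_1\ge1$ with the following property. Given $K$, for $\theta$ sufficiently large there is $A\ge1$ such that the following holds for $U\ge Af^{-1/4}$ and $D=2\lceil U^{30}\rceil$. The dynamics pinned at $(\pm D,0)$, started from its lowest path, reaches $\{\eta(0)\ge D/25\}$ before time $e^{C_1U}$ with probability at least $1-e^{-KU}$.
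\end{theorem}

We also need to know that the interface does not retreat far.

\begin{lemma}\label{l:retreat}
Let $U\ge f^{-1/4}$ and $\Delta=2\lceil U^{20}\rceil$. Outside a set of potentials of probability $e^{-U^2}$, the process started from the wedge $-|x|$ reaches $\eta(0)\le-\Delta$ before time $t$ with conditional probability at most $te^{-U^2}$.
\end{lemma}

\begin{proof}
The states are the wedge with a Young diagram $\lambda$ of faces removed. The process must visit a diagram of size $n=\Delta/2$. For such a diagram, $\log(\mu(\lambda)/\mu(\emptyset))$ equals $-2fn$ plus a sum of at most $n$ independent differences $V-V'$. This sum exceeds $fn$ with probability at most $e^{-cf^2n}$. There are at most $e^{C\sqrt n}$ diagrams, and $f^2n\ge U^{12}\gg\sqrt n$. So outside the exceptional set, $\sum_{|\lambda|=n}\mu(\lambda)/\mu(\emptyset)\le e^{-fn/2}$.

By reversibility, the probability of being at a diagram $\lambda'$ at any fixed time is at most $\mu(\lambda')/\mu(\emptyset)$. The expected number of jumps into size $n$ before time $t$ is thus at most $Cnte^{-fn/2}$.
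\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}, (ii), and of the upper bound in Theorem \ref{t:hit}]
Take $K=10^4C_1$ and $R_0=\lceil\exp(10C_1Af^{-1/4})\rceil$. For an integer $R\ge R_0$ put $U=(\log R)/(10C_1)$, and let $D,\Delta$ be as above. Let $\xi^R$ be the process with flat start, floor $0$ and ceiling $2R$. Below, $\eta$ is either the original process or $\xi^R$, and $m_t(x)=\max_{t'\le t}\eta_{t'}(x)$.

Once $\eta$ reaches a point, it dominates the wedge process started from that point. Apply Lemma \ref{l:retreat} at these hitting times, and apply Theorem \ref{t:step} to translates started at multiples of $R^{1/10}$. Outside an event of probability $R^{-900}$, the following two statements hold for $|x|\le R^5$ and $t\le R^3$.
\begin{enumerate}[label=(\alph*)]
\item $\eta_t(x)\ge\min(m_t(x),2R)-\Delta$.
\item If $0\le h\le3R/2$ and $m_t\ge h$ on $[x-D,x+D]\subset[-R^5,R^5]$, then $m_{t+2R^{1/10}}(x)\ge h+1$.
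\end{enumerate}
For (b), note that by (a) the interface dominates a system pinned at height $h-\Delta$ or $h-\Delta-1$, and that $D/25>\Delta+2$. Iterating (b) with $R=R_0$ gives the upper bound in Theorem \ref{t:hit}.

Define $R_{n+1}=R_n^2$, $a_0=2R_0^{1/10}$ and $a_{n+1}=a_n(1+R_n^{-1/2})$, so that $a_n\le2a_0$. We show by induction that, for $\xi^{R_n}$ and every $x$,
\begin{equation}\label{e:ind}
\P\bigl(m_{a_nR_n}(x)<R_n\bigr)\le R_n^{-100}.
\end{equation}
The case $n=0$ follows from (b). Assume \eqref{e:ind}, write $r=R_n$, and let $r^2\le R\le r^4$.

Put $h_i=i(r-\Delta)$ and $t_0=0$. At time $t_i$ start a copy of $\xi^r$ with floor $h_i-\Delta$, driven by the same clocks. Call layer $i$ \emph{fast} if this copy reaches height $h_{i+1}$ in every column of $[-R^5,R^5]$ within time $a_nr$. Set $t_{i+1}=t_i+a_nr$ for a fast layer, and add $2rR^{1/10}$ for a slow one.

Suppose $m_{t_i}\ge h_i$ on an interval. By (a) and \eqref{e:cone}, $\eta$ dominates the copy on this interval shortened by $R^4$ at each end, except with probability $e^{-R}$. Using (b) when the layer is slow, we get $m_{t_{i+1}}\ge h_{i+1}$ on the shortened interval. At most $2R/r\le2r^3$ layers are needed to reach height $R$. So, starting from $[-R^5,R^5]$, the intervals always contain $[-1,1]$.

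Given the potential, the layers are independent, as they use the clocks during successive time intervals. Layers at distance three or more use disjoint parts of the potential. Each is slow with probability at most $3R^5r^{-100}\le3r^{-80}$. Among seven slow layers, three are congruent modulo $3$. So seven slow layers occur with probability at most $(6r^{-77})^3$. Otherwise height $R$ is reached by time
\[
\Bigl(\frac R{r-\Delta}+1\Bigr)a_nr+12rR^{1/10}\le a_{n+1}R.
\]
The total failure probability is at most $r^{-200}$. With $R=r^2$ this proves \eqref{e:ind} for $n+1$.

For the original process we have shown, for every $R\ge R_1$, that (a) holds and $m_{2a_0R}(0)\ge R$ with probability at least $1-R^{-50}$. By Borel--Cantelli, $\liminf\eta_t(0)/t\ge1/(2a_0)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:step}}
For a set $\Omega$ of paths from $p$ to $q$, let
\[
\cv_\Omega(\phi)=\inf_{b}\sum_{\eta\in\Omega}\mu(\eta)(\phi(\eta)-b)^2,\qquad
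\ce_{p,q}(\phi)=\sum_{\{\eta,\eta'\}}\frac{\mu(\eta)\mu(\eta')}{\mu(\eta)+\mu(\eta')}(\phi(\eta)-\phi(\eta'))^2 .
\]
The second sum is over all pairs of paths from $p$ to $q$ that differ by one flip. An \emph{exit} consists of points $p,z,q$ and a set $\Omega$ of paths from $p$ to $q$ such that
\begin{equation}\label{e:exit}
\cv_\Omega\le e^{C_2U}\ce_{p,q}\qquad\text{and}\qquad\mu(\eta\in\Omega:\eta\ni z)\le e^{-U^{1/4}}\mu(\Omega),
\end{equation}
where $C_2$ is a large absolute constant. An interface \emph{has} this exit if it passes through $p,z,q$ and its restriction lies in $\Omega$. We will show that every low interface has an exit. The next three lemmas are deterministic and are proved in Section \ref{s:bar}.

\begin{lemma}\label{l:crudeP}
If $\Omega$ is the set of all paths of length $d$ from $p$ to $q$, then $\cv_\Omega\le e^{C(d+M(p,d))}\ce_{p,q}$.
\end{lemma}

Let $B$ be a good box with $fk\le\gamma s$, where $\gamma$ is a small absolute constant. Let $p,q\in B$ lie within $10sk$ of the axis, with length $n\in[d_0/10,4k]$ and $|h|\le4w(n)$. Split the interval between them into $2^i$ nested \emph{cells of order $i$}, with lengths within one of $n_i=2^{-i}n$. Let $i_*$ be the first $i\ge1$ with $n_i\le d_0$. A path is \emph{$i$-regular} if $|h|\le4w(n_j)$ across each of its cells of order $j\in[i,i_*]$. The condition for $j=i_*$ always holds. Let $\Omega(B,p,q)$ be the set of $1$-regular paths from $p$ to $q$.

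\begin{lemma}\label{l:poinc}
For $\Omega=\Omega(B,p,q)$ we have $\cv_\Omega\le e^{CU}\ce_{p,q}$.
\end{lemma}

An exit with such an $\Omega$ is called an \emph{exit in $B$}.

\begin{lemma}\label{l:tame}
Let $P$ be a parabola with $P''=-f/10$. Suppose $\zeta=\eta-P$ attains its minimum over $I=[x_0-2k,x_0+2k]$ at $x_0$. Let $B$ be a good box of scale $k$ with $fk\le\gamma s$, $|x_B-x_0|\le k$ and $|\sigma-P'(x_0)|\le s/20$, whose axis passes within $sk$ of $(x_0,\eta(x_0))$.
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item If $\eta$ has no exit in $B$, then $|\zeta(x)-\zeta(x')|\le w(|x-x'|)$ for all $x,x'\in I$.
\item If $fk\ge\gamma s/3$ and $s\le s_*$, a small absolute constant, then $\eta$ has an exit in $B$.
\end{enumerate}
\end{lemma}

Consider a path from $(-D,0)$ to $(D,0)$ with $\eta(0)<D/25$, and call it \emph{low}. Let $x_*$ minimise $\eta(x)-(D^2-x^2)/(20D)$. The minimum is below $-D/100$, so $x_*$ is at least $D/110$ from both ends. With $t_*=-x_*/(10D)$ we have $|t_*|\le1/10$ and
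\begin{equation}\label{e:touch}
\eta(x)\ge\eta(x_*)+t_*(x-x_*)-(x-x_*)^2/(20D).
\end{equation}

Assume for now that $U\le c_0/f$, with $c_0$ a small absolute constant. Let $k_0$ be the largest power of two with $fk_0\le\gamma\sqrt{U/k_0}$. Put $k_j=2^{-j}k_0$ and $s_j=\sqrt{U/k_j}$ for $0\le j\le J$, where $U\le k_J<2U$. Then $fk_0\ge\gamma s_0/3$. The choice of $c_0$ gives $s_0\le s_*$ and $k_0\le1/(100f)$. The choice of $A$ gives $U\ge A_0k_0^{1/3}$.

The \emph{grid boxes of generation $j$} have level $U$, scale $k_j$, slope in $(s_j/20)\Z$, and centre in $(k_j\Z\times s_jk_j\Z)\cap[-2D,2D]^2$. There are at most $U^C$ grid boxes.

\begin{lemma}\label{l:peierls}
With probability at least $1-e^{-2KU}$, every low path has an exit in a grid box.
\end{lemma}

\begin{proof}
Apply Proposition \ref{p:box} with a constant $K'\gg K$. Outside probability $U^Ce^{-K'U/2}$, all boxes of generation $J$ are good. Suppose this holds and a low path $\eta$ has no exit in a grid box.

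\emph{Step 1: bad boxes at contact points.} For $|t-t_*|\le1/100$ let $P_t(x)=tx-f(x-x_*)^2/20$. Let $x_t$ minimise $\zeta_t=\eta-P_t$ over $|x-x_*|\le1/f$. By \eqref{e:touch}, $|x_t-x_*|\le0.4/f$, and so $|P_t'(x_t)|\le0.15$. In each generation choose a grid box $B_j(t)$ placed as in Lemma \ref{l:tame}.

By part (ii) of that lemma, $B_0(t)$ is bad. Let $j=j(t)<J$ be the last generation for which $B_j(t)$ is bad. Part (i), applied to $B_{j+1}(t)$, gives $\zeta_t(x)-\zeta_t(x_t)\le Cs_jk_j$ for $|x-x_t|\le k_j$. On the other hand, minimality of $x_{t'}$ and $x_t$ gives $\zeta_t(x)-\zeta_t(x_t)\ge(t'-t)(x-x_{t'})$. Taking $x=x_{t'}\pm k_j/2$, we find
\begin{equation}\label{e:bend}
|x_{t'}-x_t|\le k_{j(t)}/2\quad\Longrightarrow\quad|t'-t|\le Cs_{j(t)}.
\end{equation}

\emph{Step 2: a disjoint family.} Select a $t$ with $j(t)$ maximal. Delete all $t'$ with $|x_{t'}-x_t|\le10k_{j(t')}$, and repeat until nothing is left. The selected boxes $B_{j(t)}(t)$ have disjoint ranges, so the procedure ends.

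By \eqref{e:bend}, the $t'$ with $j(t')=j'$ that are deleted in one round are covered by $40$ intervals of length $Cs_{j'}$. Summing over $j'\le j(t)$, one round deletes length at most $Cs_{j(t)}$. We have therefore found bad boxes with disjoint ranges and
\begin{equation}\label{e:sum}
\sum_Bs(B)\ge c_1,
\end{equation}
where $c_1>0$ is absolute.

\emph{Step 3: counting.} Fix $x_*$ and $\eta(x_*)$, for which there are at most $U^C$ choices. On $|x-x_*|\le1/f$ let $g(x)=\sup_t(\zeta_t(x_t)+tx)$. This function is convex and $1$-Lipschitz, with $g(x_*)=\eta(x_*)$. At $x_t$ it has subgradient $t$ and equals $\eta(x_t)+f(x_t-x_*)^2/20$.

Bounded convex $1$-Lipschitz functions on a unit interval have a $\delta$-net of size $\exp(C\delta^{-1/2})$ in the uniform norm \cite{Br76}. Since $fs_0k_0\ge cs_0^2$, the function $g$ is within $s_0k_0$ of one of $e^{C/s_0}$ convex $1$-Lipschitz functions $\hat g$.

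Fix $\hat g$. We claim that at most $C4^j/s_0$ boxes of generation $j$ can occur. There are $C2^j/s_0$ choices of $x_B$. Given $x_B$, the value $t$ is within $2s_0$ of the interval $[\hat g'(x_B-2k_0),\hat g'(x_B+2k_0)]$. The lengths of these intervals sum over $x_B$ to at most $C2^j$. So there are $C2^j/s_0$ choices of $(x_B,\sigma)$. Finally, $y_B$ is within $Cs_jk_j$ of
\[
\min_{|x-x_B|\le k_j}\bigl(g(x)-f(x-x_*)^2/20-\sigma(x-x_B)\bigr),
\]
and $\hat g$ determines this minimum to within $s_0k_0$. This leaves $C2^{j/2}$ choices and proves the claim.

By independence, the probability that these boxes contain a bad family with disjoint ranges satisfying \eqref{e:sum} is at most
\[
e^{-K'c_1U/2}\prod_B\bigl(1+e^{-K'Us(B)/2}\bigr)\le\exp\Bigl(-\frac{K'c_1U}2+\frac C{s_0}\sum_j4^je^{-K'Us_02^{j/2}/2}\Bigr).
\]
Since $Us_0\ge1$, the last term is at most $CU$, and so is the logarithm of the size of the net. A union bound, with $K'$ large, finishes the proof.
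\end{proof}

\begin{proof}[Proof of Theorem \ref{t:step}]
We claim that, with probability at least $1-e^{-2KU}$, there is a family of at most $U^C$ exits such that every low path has one of them. For $U\le c_0/f$ this is Lemma \ref{l:peierls}.

For $U>c_0/f$ take $k=\lceil15U/c_0\rceil$. By Proposition \ref{p:crude} we may assume $M(p,2k)\le k$ for all $p\in[-D,D]^2$. Let $p,z,q$ be the points of $\eta$ over $x_*-k$, $x_*$ and $x_*+k$, and let $\Omega$ contain all paths from $p$ to $q$. By \eqref{e:touch}, the highest path of $\Omega$ passes at least $8k/9$ above $z$. Its area thus exceeds that of any path through $z$ by at least $k^2/3$. The paths through $z$ therefore carry a fraction at most $4^ke^{2k-fk^2/3}\le e^{-k}$ of the weight. With Lemma \ref{l:crudeP}, this gives an exit and proves the claim.

Let $\phi$ be supported on low paths. For one exit, fix the path outside $[p,q]$ and compare $\phi$ with its mean over $\Omega$. By \eqref{e:exit},
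\[
\sum_{\eta\in\Omega,\ \eta\ni z}\mu\phi^2\le2e^{C_2U}\ce_{p,q}(\phi)+2e^{-U^{1/4}}\sum_{\eta\in\Omega}\mu\phi^2 .
\]
Sum over the outside paths and over the exits. Since $U^Ce^{-U^{1/4}}\to0$, we obtain $\sum\mu\phi^2\le e^{2C_2U}\ce(\phi)$, where $\ce$ is the Dirichlet form of the pinned dynamics.

So the generator killed on leaving the low paths has all eigenvalues at most $-e^{-2C_2U}$. Starting from $\eta$, the process stays low up to time $t$ with probability at most
\[
\bigl(\mu(\text{all paths})/\mu(\eta)\bigr)^{1/2}\exp(-te^{-2C_2U}).
\]
By Proposition \ref{p:crude}, the first factor is at most $e^{CD^2}$ outside probability $e^{-2KU}$. Take $C_1=3C_2$.
\end{proof}

\section{Barrier estimates}\label{s:bar}

This section is deterministic. The absolute constants are chosen in the following order: $\gamma$, then an integer $m$ used in Lemma \ref{l:tame}, then $\vep$ and $s_*$. The level $U$ is large.

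\begin{proof}[Proof of Lemma \ref{l:crudeP}]
Join each $\eta$ to the highest path by at most $d^2$ upward flips. The force only increases the weight along this route. So every edge used has conductance at least $\frac12e^{-2M(p,d)}\mu(\eta)$. An edge is used by at most $2^d$ paths. Take $b$ to be the value of $\phi$ at the highest path and apply Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:poinc}]
All skeleton points below are reached from $p$ or $q$ by at most two displacements of size $4w(n_i)$ for each $i\ge1$. Summing the geometric series shows that they lie in $B$.

\emph{Step 1: regular paths carry half of the weight.} Fix the heights at the ends of a cell of order $i$, with $|h|\le4w(n_i)$. We claim that the $i$-regular paths carry at least half of $Z$.

Reveal the unforced polymer one order at a time. Suppose a cell of order $j$ satisfies its constraint. Since $4\cdot2^{-5/8}-2>1/2$, a child can violate its constraint only if the midpoint is at least $w(n_j)/2$ from the chord. By \eqref{e:dev} this has probability at most $Cke^{-cu(n_j)}\le Cke^{-cd_0}$. A union bound over the cells proves the claim, because $k\le U^3$ and $d_0\ge U^{1/3}$.

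An $i$-regular path stays within $Cw(n_i)$ of the chords of its cells of order $i$. Also
\begin{equation}\label{e:force}
fd\,w(d)=(fk/s)\,U(d/k)^{13/8}\le C\gamma u(d)\qquad\text{for }d\le4k.
\end{equation}

\emph{Step 2: one change of scale.} Let $J$ consist of four consecutive cells of order $i$, with fixed ends. Let $\pi$ be $\mu$ normalised on the $i$-regular paths over $J$. Let $S$ be the skeleton formed by the three inner heights. There are at most $Ck^3$ skeletons. By Step 1, \eqref{e:good}, \eqref{e:force} and Proposition \ref{p:shape}, each has probability at least $\pi_*=k^{-C}e^{-Cu(n_i)}$.

Any two skeletons are connected by moves that change one height by $2$. Indeed, each increment ranges over an interval containing at least two values. If $S$ exceeds $S'$ somewhere, take a maximal run of points on which $S-S'$ is largest. The first point of the run whose outgoing increment is not maximal exists and can be lowered.

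Let $J'$ range over the three unions of two adjacent cells of $J$. Write $\E_{J'}$ and $\Var_{J'}$ for the conditional mean and variance given the path outside $J'$. Given $S$, the four pieces are independent. So the Efron--Stein inequality gives
\[
\E_\pi\Var(\phi\mid S)\le2\sum_{J'}\E_\pi\Var_{J'}\phi.
\]
If $S$ and $S'$ differ only at the middle of $J'$, then $\E_{J'}\phi$ has the same conditional mean under both. Hence
\[
\bigl(\E_\pi[\phi\mid S]-\E_\pi[\phi\mid S']\bigr)^2\le4\pi_*^{-1}\E_\pi\Var_{J'}\phi .
\]
Summing along chains of moves, we get
\begin{equation}\label{e:rec}
\Var_\pi\phi\le k^Ce^{Cu(n_i)}\sum_{J'}\E_\pi\Var_{J'}\phi .
\end{equation}

\emph{Step 3: iteration.} The quantity $\cv_\Omega$ increases with $\Omega$. An $(i-1)$-regular path on two cells of order $i-1$ is an $i$-regular path on four cells of order $i$. So \eqref{e:rec}, multiplied by the total weight, bounds $\cv$ on two cells of order $i-1$ by a sum of the same quantities at order $i$.

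Iterate from $i=2$ to $i=i_*$. At the last order apply Lemma \ref{l:crudeP}, which costs $e^{Cd_0}$ in a good box. There are at most $3^{i_*}$ nested sequences of intervals, and each contributes at most $\ce_{p,q}$ after summing over the outside paths. The total factor is $\exp(C\log^2k+C\sum_iu(n_i)+Cd_0)\le e^{CU}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:tame}]
Call an interval \emph{tame} if $|\zeta(x)-\zeta(x')|\le w(|x-x'|)$ on it. On a tame subinterval of $I$, every pair of points of $\eta$ has $|h|\le2w(d)$. So the restriction of $\eta$ is regular.

(i) Let $[a,b]\ni x_0$ be a maximal tame subinterval of $I$, with length $n$. Suppose it is not $I$. By symmetry we may assume that $b$ is not the right end of $I$. Then there is $x\in[a,b]$ with
\[
|\zeta(b+1)-\zeta(x)|>w(b+1-x).
\]
Since $\zeta$ is $2$-Lipschitz, $d:=b-x$ is at least $d_0/10$, and $|\zeta(b)-\zeta(x)|\ge w(d)-2$.

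Suppose first that $d\le0.9n$. Then $x'=x-\lfloor d/10\rfloor\ge a$, and $|\zeta(b)-\zeta(x')|\le1.1^{5/8}w(d)$. Since $1.1^{5/8}<1.1$, the value $\zeta(x)$ is at least $cw(d)$ from the chord over $[x',b]$. The same holds for $\eta$, because $fd^2\le C\gamma w(d)$.

Let $p,z,q$ be the points of $\eta$ over $x',x,b$. By \eqref{e:dev}, \eqref{e:force} and Step 1 above, the paths through $z$ carry a fraction at most $2\exp(-(c-C\vep-C\gamma)u(d))$ of $\mu(\Omega(B,p,q))$. Since $u(d)\ge cU^{1/3}$, this is an exit, contrary to the hypothesis.

So $d>0.9n$. We claim that $b-x_0\ge0.8n$. This is clear if $x>x_0$. Let $x\le x_0$. If $\zeta(b+1)<\zeta(x)$, then $\zeta(x)-\zeta(x_0)>w(x_0-x)$, which contradicts tameness. Hence $\zeta(b)-\zeta(x_0)\ge\zeta(b)-\zeta(x)\ge w(d)-2$, and tameness gives the claim.

Thus $x_0-a\le0.2n<2k$, so $a$ is not the left end of $I$. The same argument at $a$ gives $x_0-a\ge0.8n$, a contradiction.

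(ii) By (i) we may assume that $I$ is tame. Let $p,z,q$ be the points of $\eta$ over $x_0-k$, $x_0$ and $x_0+k$, and let $\Omega=\Omega(B,p,q)$. Set $\ca(g)=\int(\Lambda(g')+fg)$.

Let $m=2^i$. For small $s_*$ we have $i\le i_*$. Fix a skeleton of order $i$ of a path in $\Omega$, and let $g$ be its linear interpolation. By \eqref{e:good} and Step 1 above, the paths of $\Omega$ with this skeleton have total log weight
\begin{equation}\label{e:action}
\ca(g)+\text{const}+O\bigl(\vep mU+\gamma m^{-5/8}U\bigr).
\end{equation}

Let $g_0$ interpolate $p,z,q$, with slopes $\sigma_-,\sigma_+$. For $v$ vanishing at $0$ and $k$ we have $\int_0^k(fv-v'^2/2)\le f^2k^3/24$. As $\Lambda''\le-1$, every $g$ through $z$ satisfies
\[
\ca(g)\le\ca(g_0)+f^2k^3/12.
\]
Minimality at $x_0$ gives $\sigma_+-\sigma_-\ge-fk/10$. Let $g_1$ be $g_0$ with its middle vertex raised by $y=fk^2/2$. All slopes of $g_0$ and $g_1$ lie in $[-\frac14,\frac14]$, so
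\[
\ca(g_1)-\ca(g_0)\ge fky-1.1\,\frac{fky}{10}-1.1\,\frac{y^2}k=0.17f^2k^3 .
\]
After rounding to the lattice, which costs $O(m)$, $g_1$ gives an admissible skeleton.

We have $f^2k^3\ge\gamma^2U/9$. Choose $m$ large and then $\vep$ small, so that the error in \eqref{e:action} is below $0.01f^2k^3$. There are at most $k^{Cm}$ skeletons. Hence the paths through $z$ carry a fraction at most $e^{-cU}$ of $\mu(\Omega)$, and we have an exit.
\end{proof}

\section{Polymer estimates}\label{s:poly}

\begin{proof}[Proof of Proposition \ref{p:crude}]
For fixed $\lambda$ we have $\E e^{\lambda|V|}\to1$ as $\theta\to\infty$. Take $\lambda=(K+2)/\delta$ and a union bound over the $2^d$ paths. This gives the tail bound.

Next, $\log Z$ differs from the logarithm of the number of paths by at most $M$. Letting $d\to\infty$ shows that $\Lambda$ is within $\delta$ of the entropy function of simple random walk. The usual bounds on binomial coefficients give the second statement.
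\end{proof}

\begin{proof}[Proof of Proposition \ref{p:shape}]
At the minimiser $\rho$, let $a=\Psi'(\rho)$ and $b=\Psi'(\theta-\rho)$. Then $\sigma=(b-a)/(a+b)$, and differentiation gives
\[
-\Lambda''(\sigma)=\frac{(a+b)^3}{4\bigl(a|\Psi''(\theta-\rho)|+b|\Psi''(\rho)|\bigr)}.
\]
The function $G=\Psi'^2+\Psi''$ is positive, since it vanishes at infinity and
\[
G(x)-G(x+1)=2x^{-2}\bigl(\Psi'(x)-x^{-1}-x^{-2}/2\bigr)>0.
\]
Hence $-\Lambda''\ge(a+b)^2/(4ab)=1/(1-\sigma^2)$. For $|\sigma|\le1/2$ and $\theta$ large we have $\rho/\theta\in[\frac15,\frac45]$. As $|\Psi''|/\Psi'^2\to1$ at infinity, this lower bound is asymptotically an equality there. The bound on $|\Lambda|$ follows from the previous proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:tails}]
(i) We use the polymer form \cite{LS23} of the identity of Rains and of \cite{EJS20}. Let $\lambda=\rho-\rho'>0$, and let $q$ be reached from $o$ by $m$ upward and $n$ downward steps. Change the parameter of the first $m$ variables on the upper ray from $\rho$ to $\rho'$, and then use (S1). This gives
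\[
\E\bigl[Z^{\rho,\rho'}(q)^\lambda\bigr]=\theta^{\lambda(m+n)}\Bigl(\frac{\Gamma(\rho')}{\Gamma(\rho)}\Bigr)^m\Bigl(\frac{\Gamma(\theta-\rho)}{\Gamma(\theta-\rho')}\Bigr)^n .
\]
Take $o=p-(2,0)$. Then $Z^{\rho,\rho'}(q)$ is at least $Z(p,q)$ times two independent weights. By Jensen's inequality their $\lambda$th moments are at least $e^{-C\lambda}$.

Centre $[\rho',\rho]$ at the minimiser defining $\Lambda$, with $\lambda\le\theta/10$. Since $|\Psi''|\le C\theta^{-2}$ in the relevant range, the midpoint rule gives $\log\E e^{\lambda X}\le C\lambda+C\lambda^3d/\theta^2$. Now choose $\lambda=c\theta\sqrt{v/d}$.

(ii) This is the argument of \cite{PV18}; see \cite{LS24} for its use with the O'Connell--Yor polymer. By Dufresne's identity \cite{Du90}, we may write $1/G_z=2\int_0^\infty e^{2(B_z(t)-\theta t)}dt$ with independent Brownian motions $B_z$. Then $X$ is a convex function of these Gaussian processes.

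By Ehrhard's inequality \cite{Eh83}, the function $v\mapsto\Phi^{-1}(\P(X\le v))$ is concave, where $\Phi$ is the normal distribution function. By (S3) it is at most $-1$ at $-C_\theta d^{1/3}$ and at least $1$ at $C_\theta d^{1/3}$. To the left of these points it therefore falls at rate at least $c_\theta d^{-1/3}$, which gives the bound.
\end{proof}

The next proof extends the interval estimates of \cite[Section 4]{BB24} to all scales inside a box. The chaining is of the kind used in \cite{BGZ21,BSS24}.

\begin{proof}[Proof of Proposition \ref{p:box}]
\emph{Step 1: one scale.} Fix $\vep'$ and $K'$. Let $A_0n^{1/3}/2\le v\le10n$ and $t=v/n^{1/3}$. Let $\Pi$ be a parallelogram of slope $\sigma$, length $2n$ and height $2\sqrt{vn}$. We claim that, outside probability $e^{-K't^{3/2}}$, all pairs in $\Pi$ of length in $[n/2,n]$ have $|X|\le\vep'v$.

Let $c_2$ be a small absolute constant. If $v\ge c_2n$, the claim follows from Proposition \ref{p:crude} and a union bound over the $Cv^2$ starting points. In this case the bound also covers shorter pairs, and $M(p,3n)$.

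Let $v<c_2n$, so that all slopes below lie in $[-\frac12,\frac12]$. Put $n_i=2^{-i}n$. Cover a neighbourhood of $\Pi$ by meshes with spacings of order $n_i$ and $n_i^{2/3}$. Here $i$ runs from a large constant $i_0$ until $n_i$ is of a large constant size. Each point of $\Pi$ can be joined to the mesh of index $i_0$, on either side, through one point of each finer mesh. We can arrange that the segment of index $i$ has length of order $n_i$ and $|h|\le Cn_i^{2/3}$. There are at most $C4^it$ possible segments of index $i$.

Let $\delta\ll\vep'$. By Proposition \ref{p:tails}, (ii), all of these segments have $X\ge-\delta2^{-i/4}v$, outside probability
\[
\sum_iC_\theta4^it\exp(-c_\theta\delta^2t^22^{i/6}).
\]
By both parts of that proposition, all pairs in the mesh of index $i_0$ with length in $[n/4,2n]$ have $|X|\le\delta v$, outside probability
\[
C(i_0)\,t\,\bigl(C_\theta e^{-c_\theta\delta^2t^2}+e^{-c\theta(\delta t)^{3/2}}\bigr).
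\]
For $\theta$ large and then $A_0$ large, these probabilities sum to at most $e^{-K't^{3/2}}$.

Given $p,q$, follow the chains inwards to mesh points $p',q'$. Supermultiplicativity bounds $Z(p,q)$ below by $Z(p,p')Z(p',q')Z(q',q)$. Follow the chains outwards to $p'',q''$. Then $Z(p,q)\le Z(p'',q'')/(Z(p'',p)Z(q,q''))$. By Proposition \ref{p:shape}, the deterministic terms on the two sides differ by at most $Cv(2^{-i_0}+t^{-1/2})$. This proves the claim.

\emph{Step 2: all scales.} Consider pairs with $d\in[n/2,n]$, where $n=6k2^{-j}\ge d_0$. Let $i\ge0$ be minimal with $h^2\le4^in\,u(n)$, and put $v=4^iu(n)$. Then $v\le10n$ and $v\le C(u(d)+h^2/d)$. The pairs with given $i,j$ and a point in $B$ are covered by $C4^j$ parallelograms. For these, $t^{3/2}\ge c8^i2^{j/8}Us$.

Pairs with $d\le d_0$, and the condition on $\sum|V|$, are covered by $C(k/d_0)^2$ parallelograms with $n=v=d_0$. For these, $t^{3/2}=(k/d_0)^{1/8}Us$. Since $Us\ge A_0^{3/2}$, a union bound gives the result for $\vep'$ small and $K'$ large.
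\end{proof}

The last proof combines comparison with a stationary model, as in \cite{CP15}, with independent trials.

\begin{proof}[Proof of Lemma \ref{l:valley}]
Take the corner $o=p^--(2,0)$ and $\rho=\theta/2-Rn^{-1/3}$, with $R\gg\sqrt A$. Split $Z^\rho=Z^\uparrow+Z^\downarrow$ according to the first step. Under the monotone coupling of the variables on the lower ray, $Z^\downarrow\le Z^{\theta/2}$.

By (S1) and a Taylor expansion, at the point $(0,0)$ we have $\E\log Z^\rho-\E\log Z^{\theta/2}\ge c_\theta R^2n^{1/3}$. By (S2) and Chebyshev's inequality, $Z^\downarrow\le Z^\uparrow$ at this point outside probability $C_\theta R^{-3}$.

Exchanging the ends of crossing paths shows that $Z^\uparrow(0,y)/Z^\downarrow(0,y)$ and $Z^\uparrow(0,y)/Z(p^-,(0,y))$ both increase with $y$. So on this event, for $0\le y'<y\le w$,
\[
\frac{Z(p^-,(0,y))}{Z(p^-,(0,y'))}\le\frac{Z^\uparrow(0,y)}{Z^\uparrow(0,y')}\le2\,\frac{Z^\rho(0,y)}{Z^\rho(0,y')}.
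\]

Argue in the same way on the right after reflection, using an independent copy of the potential in column $0$. This changes the logarithms by at most $\log^2n$, with probability $1-o(1)$. We obtain
\[
S(y)-S(y')\le Y(y)-Y(y')+C\log^2n.
\]
By (S1), $Y$ is a random walk with drift at most $C_\theta Rn^{-1/3}$ and variance at least $c_\theta$.

Split $[0,w]$ into $N$ equal intervals, where $N\gg R^2\sqrt A$ does not depend on $n$. By the central limit theorem, $Y$ falls by at least $c_\theta\sqrt{w/N}$ across each of them with probability at least $1/4$. These $N$ trials are independent. Choose $R$ and then $N$ so that $C_\theta R^{-3}+(3/4)^N<\kappa/2$. The lemma follows with $\delta$ a small multiple of $A^{1/4}N^{-1/2}$.
\end{proof}

\end{document}
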